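\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\rot}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\widetilde\Omega}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Marked lengths of convex billiards with rotational symmetry]{Marked length spectrum rigidity for analytic convex billiards with a rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

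\begin{abstract}
We study strictly convex billiard tables with real analytic boundary which are invariant under a rotation of order $m\geq 4$. We show that, within an explicit open and dense subset of this class, the marked length spectrum determines the table up to isometry. The tables need not have an axis of symmetry, nor be close to an ellipse. Along the way, we prove that for any analytic convex table the marked length spectrum determines the whole Birkhoff normal form of a maximal periodic orbit, provided that this orbit is unique and hyperbolic. No assumption is made on its homoclinic intersections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\emph{Convex billiards} have many periodic orbits, and it is an old problem to decide how much of the shape of the table is recorded by their lengths. In this paper, a \emph{table} is a bounded convex domain $\Omega\subset\R^2$ whose boundary is real analytic and has positive curvature. For each rational number $P/Q\in(0,1)$ in lowest terms, there are periodic orbits which bounce $Q$ times while winding $P$ times around $\Omega$. The longest of them are called \emph{maximal}, and we denote their length by $\ML_\Omega(P/Q)$. The function $\ML_\Omega$ is the \emph{(maximal) marked length spectrum}. It carries the same information as Mather's $\beta$-function. The following question, a dynamical counterpart of Kac's problem, grew out of the work of Guillemin and Melrose \cite{GM}; see \cite{KS2,So}, and \cite{F} for a recent account.

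\begin{question}\label{q:main}
If $\ML_\Omega=\ML_{\tO}$, are $\Omega$ and $\tO$ isometric?
\end{question}

When $\Omega$ is an ellipse, the question is tied to the Birkhoff conjecture; see for instance \cite{KS1,BM2}. For general tables, Vig \cite{V} showed that marked isospectral sets are compact, and Fierobe, Kaloshin and Trujillo \cite{FKT} proved a unique continuation property of the $\beta$-function. Huang, Kaloshin and Sorrentino \cite{HKS} showed that, generically, $\ML_\Omega$ determines the eigenvalues of the maximal periodic orbits.

Away from ellipses, the results we know of which recover the shape from lengths all assume an \emph{axis of symmetry}. Colin de Verdi\`ere \cite{CdV} obtained rigidity for analytic tables with the two axes of an ellipse, by reconstructing the boundary from the Birkhoff normal form of a $2$-periodic orbit. De Simoi, Kaloshin and Leguil \cite{DKL} proved an analogue for analytic dispersing billiards with the same symmetries. In finite smoothness, there are no isospectral deformations among axially symmetric tables near the disc \cite{DKW}, nor among doubly symmetric tables near an ellipse \cite{FKS}. In the analytic case there is a clear reason for the axis, pointed out in \cite{CdV,DKL}: a Birkhoff normal form has only one coefficient for every two Taylor coefficients of the boundary.

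We answer Question \ref{q:main} in a class of tables which in general have no axis. Call a table \emph{$m$-symmetric} if it is invariant under the rotation $\rot$ of angle $2\pi/m$ about the origin. For $m\geq 2$, let $R$ be the largest distance from the origin to $\partial\Omega$, and call the points where it is attained the \emph{farthest points}. We denote by $\cS_m$ the set of $m$-symmetric tables such that
\begin{enumerate}
\item there are exactly $m$ farthest points;
\item the curvature $\kappa$ at these points satisfies $\kappa>1/R$ (one always has $\kappa\geq 1/R$).
\end{enumerate}
We denote by $\cS_m^*\subset\cS_m$ the set of tables for which, in addition,
\begin{enumerate}
\setcounter{enumi}{2}
\item the derivative of the curvature does not vanish at the farthest points.
\end{enumerate}
The set $\cS_m^*$ is open and dense among $m$-symmetric tables (Lemma \ref{l:dense}). No table in $\cS_m^*$ has an axis of symmetry.

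\begin{theoalph}\label{t:main}
Let $m\geq4$, let $\Omega\in\cS_m^*$ and let $\tO\in\cS_m$. If $\ML_\Omega=\ML_{\tO}$, then $\Omega$ and $\tO$ are isometric.

In fact, it suffices that for each $p\in\{1,2\}$ the two spectra agree at $\frac pm+\frac1{nm}$ for infinitely many integers $n\geq 1$.
\end{theoalph}

Let us be precise about the scope of this statement. It is global: the two tables are not assumed to be close to each other, or to an integrable table. On the other hand, both are assumed to lie in $\cS_m$, and we do not settle Question \ref{q:main} for tables with no symmetry at all.

For the Laplace spectrum, generic analytic domains are determined within their class if they have an axis of symmetry (Zelditch \cite{Z}) or a centre of symmetry (Hezari and Zelditch \cite{HZ}). These results use higher wave invariants, whereas Theorem \ref{t:main} uses only perimeters of polygons.

\subsection{Main steps and ideas of the proof}

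The first step needs no symmetry, as the case $m=1$ is allowed. The normal form in its statement is that of the return map modulo $\rot$ (see Subsection \ref{ss:bnf}).

\begin{theoalph}\label{t:bnf}
Let $m\geq1$, and let $p,q,p',q'$ be integers with $0<p<mq$, $q'\geq0$ and $qp'-pq'=1$. Let $\Omega,\tO$ be $m$-symmetric tables. Assume that in each of them the maximal orbit of rotation number $\frac p{mq}$ is unique up to powers of $\rot$, and hyperbolic. If $\ML_\Omega$ and $\ML_{\tO}$ agree at $\frac{np+p'}{m(nq+q')}$ for infinitely many $n\geq 1$, then these two orbits have the same Birkhoff normal form.
\end{theoalph}

For analytic tables, this extends the result of \cite{HKS} from the eigenvalue to all Birkhoff invariants. It also removes the transversality and non-degeneracy assumptions made there on the homoclinic orbit: the separatrices may cross, be tangent, or coincide.

As in \cite{HKS}, we use maximal orbits which approximate a homoclinic orbit. We split each of them into a long passage governed by the normal form and a short excursion governed by a gluing map, and we consider the curve on which the gluing map preserves the local first integral. This decomposition and this curve appear in \cite{DKL} and in the work of De Simoi, Leguil, Vinhage and Yang \cite[Subsection 3.2]{DLVY}, where the homoclinic point is transverse and Lyapunov exponents are expanded term by term. We do not expand. We show instead that the lengths are values of the Legendre transform of a function $-J(\zeta)\log\zeta+\Upsilon(\zeta)$, where $J$ encodes the normal form and $\Upsilon$ is a Puiseux series. Two such functions are either equal or strictly ordered near $0$, and the Legendre transform preserves the order.

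The second step explains why no axis is needed. If $\Omega\in\cS_m$ and $1\leq p\leq m/2$, then joining each farthest point to its image under $\rot^p$ produces a maximal orbit $\cO_p$. All these orbits are reflected by the \emph{same} germ of curve, at \emph{different} angles.

\begin{theoalph}\label{t:two}
Let $m\geq4$, and let $\Omega\in\cS_m^*$ and $\tO\in\cS_m$ have the same radius $R$. If the Birkhoff normal forms of $\cO_1$ and of $\cO_2$ are the same in both tables, then the tables are isometric.
\end{theoalph}

We solve for the even and odd Taylor coefficients in pairs, using a non-zero cubic coefficient. This scheme comes from \cite{Z} and \cite{CG}, where the second equation is supplied by quantum invariants. Here it has to come from the second orbit. The difficulty is that, after rescaling, $\cO_1$ and $\cO_2$ give the \emph{same} equation at leading order. The missing information appears one order higher, and we have to compute the relevant determinant exactly. It turns out to be non-zero at every order and for every value of $R\kappa>1$ (Proposition \ref{p:det}). Theorem \ref{t:main} follows from Theorems \ref{t:bnf} and \ref{t:two}.

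\subsection{Isospectral deformations and tables with an axis}

The \emph{length spectrum} is the set of lengths of all periodic orbits, with no marking. Sarnak's question on the rigidity of isospectral deformations (see \cite{DKW}) has a positive answer in our class.

\begin{theoalph}\label{t:def}
Let $m\geq4$, and let $(\Omega_\tau)_{\tau\in[0,1]}$ be a family of $m$-symmetric tables whose support functions vary continuously in the $C^2$ topology. If $\Omega_0\in\cS_m^*$ and all the $\Omega_\tau$ have the same length spectrum, then they are all isometric.
\end{theoalph}

When there is an axis, one orbit is enough, and we obtain the following complement to Theorem \ref{t:main}. For $m=2$, the passage from the normal form to the boundary is due to Colin de Verdi\`ere \cite{CdV}.

\begin{theoalph}\label{t:axis}
Let $m\geq2$, and let $\Omega,\tO\in\cS_m$ each have an axis of symmetry. If $\ML_\Omega$ and $\ML_{\tO}$ agree at $\frac1m+\frac1{nm}$ for infinitely many $n$, then $\Omega$ and $\tO$ are isometric.
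\end{theoalph}

\section{Preliminaries}

\subsection{Billiard maps and maximal orbits}\label{ss:am}

Let $\Omega$ be an $m$-symmetric table, $m\geq1$. We parametrize $\partial\Omega$ counterclockwise and at constant speed by an $m$-periodic map $\gamma$, so that $\gamma(x+1)=\rot\gamma(x)$. We set $\ell(x,y):=|\gamma(x)-\gamma(y)|$ for $x\leq y\leq x+m$.

The billiard map lifts to an analytic diffeomorphism $F\colon(x_0,x_1)\mapsto(x_1,x_2)$ of the strip $\mathcal M:=\{0<y-x<m\}$. It extends continuously to the closed strip, and preserves each boundary line. It commutes with $(x,y)\mapsto(x+1,y+1)$, which we again denote by $\rot$. The form $\lambda:=-\partial_1\ell(x,y)\,dx$ satisfies $\rot^*\lambda=\lambda$ and $F^*\lambda-\lambda=d\ell$. Hence, for $H=\rot^bF^a$ with $a\geq0$,
\begin{equation}\label{e:action}
H^*\lambda-\lambda=d\ell_H,\qquad\text{where }\ \ell_H:=\sum_{i=0}^{a-1}\ell\circ F^i.
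\end{equation}
The invariant area form is $d\lambda=\sin\vartheta\,ds\wedge d\vartheta$, where $s$ is the arclength and $\vartheta$ is the angle between the chord and the tangent.

\begin{defi}[Maximal configuration]
A \emph{configuration} is a sequence $(x_i)_{i\in\Z}$ with $x_i\leq x_{i+1}\leq x_i+m$. It is \emph{maximal} if each of its finite segments maximizes $\sum\ell(x_i,x_{i+1})$ among segments with the same endpoints and the same number of terms. Given integers $0<P<mQ$, it has \emph{type} $(P,Q)$ if $x_{i+Q}=x_i+P$ for all $i$. We let $L(P,Q)$ be the maximum of $\sum_{i=0}^{Q-1}\ell(x_i,x_{i+1})$ over the configurations of type $(P,Q)$.
\end{defi}

Since $\ell(x+1,y+1)=\ell(x,y)$, Aubry--Mather theory applies on the quotient by $\rot$.

\begin{prop}[see \cite{Ba,MF}]\label{p:am}\quad
\begin{enumerate}
\item A configuration of type $(P,Q)$ realizes $L(P,Q)$ if and only if it is maximal. In that case it is a billiard orbit.
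\item For such a configuration and all $a,b,i\in\Z$, the number $x_{i+a}+b-x_i$ has the same sign (positive, negative or zero) as $aP+bQ$.
\item A pointwise limit of maximal configurations is maximal.
\end{enumerate}
\end{prop}

In particular, $L(P,Q)/Q$ depends only on $P/Q$. If $\frac P{mQ}=\frac{P'}{Q'}$ with $P',Q'$ coprime, then
\begin{equation}\label{e:LML}
L(P,Q)=\frac Q{Q'}\,\ML_\Omega\Big(\frac P{mQ}\Big),
\end{equation}
and the maximal configurations of type $(P,Q)$ are the lifts of the maximal orbits of rotation number $\frac P{mQ}$.

\subsection{The Birkhoff normal form of a maximal orbit}\label{ss:bnf}

A maximal configuration of type $(p,q)$ gives a fixed point $O$ of the return map $G:=\rot^{-p}F^q$. By MacKay and Meiss \cite{MM}, the trace of $DG_O$ is at least $2$. If $O$ is hyperbolic, its eigenvalues are therefore $e^{\pm\chi}$, with $\chi>0$.

\begin{theorem}[Moser \cite{Mo}]\label{t:moser}
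Let $O$ be a fixed point of an analytic map $G$ which preserves an analytic area form, with eigenvalues $e^{\pm\chi}$, $\chi>0$. There are analytic coordinates $(\xi,\eta)$ centred at $O$, in which the area form is $d\eta\wedge d\xi$, and an analytic function $B(E)=\chi E+O(E^2)$, such that
\begin{equation}\label{e:nf}
G(\xi,\eta)=\big(e^{B'(E)}\xi,\;e^{-B'(E)}\eta\big),\qquad E:=\xi\eta.
\end{equation}
The series $B$ is invariant under formal area-preserving conjugacies.
\end{theorem}

We call $B$ the \emph{Birkhoff normal form}. It is the same at all images of $O$ under $F$ and $\rot$, because these maps preserve area and commute with $G$.

\subsection{The support function}\label{ss:support}

Let $\mathbf n(\psi):=(\cos\psi,\sin\psi)$ and $h(\psi):=\sup_{z\in\Omega}z\cdot\mathbf n(\psi)$. The boundary point with outer normal $\mathbf n(\psi)$ is $h\mathbf n+h'\mathbf n'$, and the radius of curvature there is $h+h''$. The farthest points correspond to the maxima of $h$. Thus $\Omega\in\cS_m$ means that $h$ has a single maximum point modulo $2\pi/m$, at which $h''<0$, and $\Omega\in\cS_m^*$ means that moreover $h'''\neq0$ at this point.

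\begin{lemma}\label{l:dense}
Among $m$-symmetric tables, $\cS_m$ is open for the $C^2$ topology on $h$, and $\cS_m^*$ is open for the $C^3$ topology. Any $m$-symmetric table can be moved into $\cS_m^*$ by adding to $h$ an arbitrarily small trigonometric polynomial of degree at most $2m$.
\end{lemma}

\begin{proof}
Openness is clear. If $h$ is maximal at $0$, subtract $\varepsilon(1-\cos m\psi)(1+\varepsilon'\sin m\psi)$, where $\varepsilon>0$ is small and $|\varepsilon'|<1$. The new table is in $\cS_m$, and it is in $\cS_m^*$ for all but at most one value of $\varepsilon'$.
\end{proof}

We will use the generating function of Bialy and Mironov \cite{BM1}. Give the coordinates $(x,r)$ to the line $\{z\cdot\mathbf n(x)=r\}$, oriented by $\mathbf n'(x)$. Consider a reflection with angle $\vartheta$ at the point with normal $\mathbf n(\psi)$. The incoming line $(x,r)$ and the outgoing line $(y,r')$ are given by
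$$
x=\psi-\vartheta,\quad r=h\cos\vartheta-h'\sin\vartheta,\qquad y=\psi+\vartheta,\quad r'=h\cos\vartheta+h'\sin\vartheta.
$$
It follows that $dr'\wedge dy=\sin\vartheta\,ds\wedge d\vartheta$ is the area form of Subsection \ref{ss:am}, and that
\begin{equation}\label{e:BM}
r'\,dy-r\,dx=d\big(2h(\psi)\sin\vartheta\big).
\end{equation}

\section{From marked lengths to the Birkhoff normal form}

In this section we prove Theorem \ref{t:bnf}. Let $\Omega$ be as in its statement, and set
$$
(P_n,Q_n):=(np+p',\,nq+q'),\qquad L:=L(p,q),\qquad L_n:=L(P_n,Q_n).
$$
The maps $G:=\rot^{-p}F^q$ and $K:=\rot^{p'}F^{-q'}$ generate the same group as $F$ and $\rot$. By the uniqueness assumption, the fixed points of $G$ whose orbit is maximal are exactly the points $K^jO$, $j\in\Z$, where $O$ is any one of them. By Proposition \ref{p:am}(2), we have $KO\neq O$.

We fix a small open square $U\subset\mathcal M$ centred at $O$, with sides parallel to the axes, such that $KU\cap U=\emptyset$. We also require that $\overline U\cup G\overline U$ lies in a disc on which the coordinates of Theorem \ref{t:moser} are defined, and that \eqref{e:nf} holds on $\overline U$ with $B'\geq\chi/2$.

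\subsection{Maximal orbits near a homoclinic orbit}

\begin{lemma}\label{l:passage}
There is a constant $M_0$ with the following property. For each large $n$, there are an integer $1\leq M\leq M_0$ and points $z_n^-,z_n^+\in U$, whose orbits are maximal of type $(P_n,Q_n)$, such that
\begin{gather*}
G^iz_n^-\in U\quad\text{for }0\leq i\leq n-M,\qquad G^{-1}z_n^-\notin U,\qquad Gz_n^+\notin U,\\
z_n^+=G^{n-M}z_n^-,\qquad z_n^-=K^{-1}G^Mz_n^+.
\end{gather*}
\end{lemma}

\begin{proof}
Let $(x_i)$ be maximal of type $(P_n,Q_n)$, with $x_0\in[0,1)$. Fix an integer $a$ such that $1<ap/q<am-1$. For large $n$, Proposition \ref{p:am}(2) gives $1<x_{i+a}-x_i<am-1$ for all $i$. If $(x_i,x_{i+1})$ were very close to $\partial\mathcal M$, then $x_{i+a}-x_i$ would be close to $0$ or to $am$. Hence the orbit stays at distance at least $c>0$ from $\partial\mathcal M$, with $c$ independent of $n$.

Let $z_k:=G^k(x_0,x_1)$ for $k\in\Z$. Since $G^nK^{-1}=\rot^{-P_n}F^{Q_n}$ and $qP_n-pQ_n=1$, we have
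$$
z_{k+n}=Kz_k,\qquad z_{k+Q_n}=\rot z_k.
$$
By Proposition \ref{p:am}(2), both coordinates of $z_k$ increase with $k$. As $n\leq Q_n$, we get
\begin{equation}\label{e:sum}
\sum_{k=0}^{n-1}\|Gz_k-z_k\|_1\leq2.
\end{equation}

Let $\mathcal K$ be the set of points of $\mathcal M$ whose orbit is maximal, whose first coordinate is in $[0,2]$, and whose distance to $\partial\mathcal M$ is at least $c$. It contains $z_0,\dots,z_{n-1}$, and it is compact by Proposition \ref{p:am}(3). The map $G$ has no fixed point in the compact set $\mathcal K\setminus\bigcup_jK^jU$, so $\|Gz-z\|_1$ is bounded below on this set. By \eqref{e:sum}, all but at most $C$ of the points $z_0,\dots,z_{n-1}$ lie in $\bigcup_jK^jU$, with $C$ independent of $n$.

If $z_k\in K^jU$, then $z_{k-jn}\in U$. So the set $\{k\in\Z:z_k\in U\}$ has at least $n-C$ elements. By monotonicity it is an interval, and since $KU\cap U=\emptyset$ it has at most $n$ elements. We write it as $\{k_0,\dots,k_0+n-M\}$, and take $z_n^-:=z_{k_0}$ and $z_n^+:=z_{k_0+n-M}$.
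\end{proof}

\subsection{Lengths as values of a Legendre transform}

By a \emph{Puiseux series} we mean a convergent power series in $\zeta^{1/d}$, for some integer $d\geq1$, viewed as a function of small $\zeta\geq0$. In particular, it has no negative exponents.

\begin{prop}\label{p:legendre}
Let $\mathcal N$ be an infinite set of positive integers. There are an infinite subset $\mathcal N'\subset\mathcal N$, a sign $\sigma=\pm1$, and a Puiseux series $\Upsilon$ whose derivative is also a Puiseux series, such that the following holds. Let $J$ be the local inverse of $e\mapsto\sigma B(\sigma e)$, and let
$$
\Phi(\zeta):=-J(\zeta)\log\zeta+\Upsilon(\zeta).
$$
Then, for each sufficiently small $\zeta_0>0$ and all large $n\in\mathcal N'$,
\begin{equation}\label{e:legendre}
\sigma(L_n-nL)=\max_{0\leq\zeta\leq\zeta_0}\big(\Phi(\zeta)-n\zeta\big).
\end{equation}
The maximum is strictly larger than $\Phi(0)$, and it tends to $\Phi(0)$ as $n\to+\infty$.
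\end{prop}

\begin{proof}
After passing to a subset of $\mathcal N$, we may assume that the integer $M$ in Lemma \ref{l:passage} is constant and that $z_n^+\to z_*$. The gluing map $H:=K^{-1}G^M$ is analytic, and $z_n^-=Hz_n^+\to Hz_*$. By \eqref{e:nf}, both $\eta(z_n^+)$ and $\xi(z_n^-)$ tend to $0$. Since $Gz_n^+\notin U$ and $G^{-1}z_n^-\notin U$, neither $z_*$ nor $Hz_*$ is equal to $O$. Thus
$$
z_*=(\xi_*,0),\qquad Hz_*=(0,\eta_*),\qquad\xi_*\eta_*\neq0,
$$
and the function $g:=\log|\xi\cdot(\eta\circ H)|$ is analytic near $z_*$.

Let $E_n:=E(z_n^+)=E(z_n^-)$, which tends to $0$. By \eqref{e:nf}, we have $\xi(z_n^+)\eta(z_n^-)=E_n\exp((n-M)B'(E_n))$. Hence $E_n\neq0$ for large $n$, and
\begin{equation}\label{e:closing}
g(z_n^+)=\log|E_n|+(n-M)B'(E_n).
\end{equation}
We may assume that $E_n$ has a constant sign $\sigma$. We write $e_n:=|E_n|$.

\smallskip
\emph{The length.} Write $\lambda=\eta\,d\xi+df$ in the chart, with $f$ analytic. By \eqref{e:nf}, we have $G^*(\eta\,d\xi)-\eta\,d\xi=EB''(E)\,dE$. Together with \eqref{e:action} and $\ell_G(O)=L$, this gives
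$$
\ell_G=L+EB'(E)-B(E)+f\circ G-f\quad\text{on }U.
$$
We add these identities at the points $G^iz_n^-$, $0\leq i<n-M$, and then add $\ell_H(z_n^+)$. With $\Sigma:=\ell_H+f-f\circ H$, we obtain
$$
L_n=(n-M)\big(L+E_nB'(E_n)-B(E_n)\big)+\Sigma(z_n^+).
$$
Let $\Psi:=\Sigma-E+Eg$, which is analytic near $z_*$. By \eqref{e:closing}, the last formula becomes
\begin{equation}\label{e:length}
L_n-(n-M)L=\Psi(z_n^+)+E_n-E_n\log e_n-(n-M)B(E_n).
\end{equation}

\smallskip
\emph{The gluing term.} By \eqref{e:action}, near $z_*$ we have
$$
d\Sigma=H^*(\eta\,d\xi)-\eta\,d\xi=d(E\circ H)-(E\circ H)\,d\log|\eta\circ H|-E\,d\log|\xi|.
$$
The points $z_n^+$ belong to the analytic set $\Gamma:=\{E\circ H=E\}$. Along any smooth arc in $\Gamma$, the previous identity reads $d\Sigma=dE-E\,dg$, that is,
\begin{equation}\label{e:dPsi}
d\Psi=g\,dE.
\end{equation}
We claim that there is a Puiseux series $\Pi$, whose derivative is a Puiseux series, such that for infinitely many of our $n$,
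\begin{equation}\label{e:Pi}
\sigma\Psi(z_n^+)=\Pi(e_n),\qquad g(z_n^+)=\Pi'(e_n).
\end{equation}

Suppose first that $\Gamma$ is a neighbourhood of $z_*$. Since $dE\neq0$ at $z_*$, \eqref{e:dPsi} shows that $\Psi$ is an analytic function of $E$, with derivative $g$, and the claim follows.

Otherwise, by the Newton--Puiseux theorem, $\Gamma$ is near $z_*$ a finite union of arcs $c\colon[0,\tau_0)\to\Gamma$, each analytic up to $0$, with $c(0)=z_*$. One of them contains infinitely many $z_n^+$. On this arc $E$ is not identically zero, so we can reparametrize it in such a way that $E(c(\tau))=\sigma\tau^d$. Put $\Pi(e):=\sigma\Psi(c(e^{1/d}))$. By \eqref{e:dPsi}, we have $\Pi'(e)=g(c(e^{1/d}))$, which proves the claim.

\smallskip
\emph{Conclusion.} Note that $J(\zeta)=\zeta/\chi+O(\zeta^2)$. Define
$$
\Phi(\zeta):=\Pi(J(\zeta))+J(\zeta)-J(\zeta)\log J(\zeta)+M\zeta-\sigma ML.
$$
As $J(\zeta)/\zeta$ is analytic and positive, $\Phi$ has the required form. Let $\zeta_n:=\sigma B(E_n)>0$, so that $J(\zeta_n)=e_n$ and $J'(\zeta_n)=1/B'(E_n)$. By \eqref{e:closing}, \eqref{e:length} and \eqref{e:Pi},
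$$
\sigma(L_n-nL)=\Phi(\zeta_n)-n\zeta_n,\qquad\Phi'(\zeta_n)=\frac{g(z_n^+)-\log e_n}{B'(E_n)}+M=n.
$$
Moreover $\Phi''(\zeta)=-\frac1{\chi\zeta}+O(\zeta^{1/d-1}+|\log\zeta|)$ for some $d\geq1$. Hence $\Phi$ is strictly concave on $[0,\zeta_0]$ when $\zeta_0$ is small, and $\zeta_n$ is the only maximum point in \eqref{e:legendre}. The last assertion follows from $\zeta_n>0$, $\zeta_n\to0$ and the continuity of $\Phi$.
\end{proof}

\subsection{Comparison of two tables}

\begin{proof}[Proof of Theorem \ref{t:bnf}]
We mark with a tilde the objects attached to $\tO$. By \eqref{e:LML}, we have $L_n=\widetilde L_n$ for all $n$ in an infinite set. We apply Proposition \ref{p:legendre} to $\Omega$, and then to $\tO$ with the resulting subset. Along the final subset, $L_n-nL$ and $L_n-n\widetilde L$ are both bounded, so that
\begin{equation}\label{e:sameL}
L=\widetilde L.
\end{equation}
The sequence $L_n-nL$ stays strictly above its limit if $\sigma=1$, and strictly below it if $\sigma=-1$. Hence $\sigma=\widetilde\sigma$, and the maxima in \eqref{e:legendre} are the same for $\Phi$ and $\widetilde\Phi$.

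Assume that $J\neq\widetilde J$. In the difference
$$
\Phi-\widetilde\Phi=(\widetilde J-J)\log\zeta+(\Upsilon-\widetilde\Upsilon),
$$
the first term is equivalent to a non-zero multiple of some $\zeta^k\log\zeta$. The second one is zero, or equivalent to a non-zero multiple of a power of $\zeta$. One of the two terms therefore dominates the other as $\zeta\to0$. After exchanging the tables if necessary, we have $\Phi>\widetilde\Phi$ on $(0,\zeta_0]$ for small $\zeta_0$. The maximum for $\widetilde\Phi$ is attained at a point of $(0,\zeta_0]$, so the maximum for $\Phi$ is strictly larger. This is a contradiction. Thus $J=\widetilde J$, and $B=\widetilde B$.
\end{proof}

\section{From two Birkhoff normal forms to the table}

\subsection{The regular polygonal orbits}\label{ss:polygons}

Let $\Omega\in\cS_m$, let $1\leq p\leq m/2$, and set $\varphi:=\pi p/m$. A configuration of type $(p,1)$ has length $\ell(x_0,x_0+p)=2|\gamma(x_0)|\sin\varphi$. Therefore
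\begin{equation}\label{e:R}
L(p,1)=2R\sin\varphi,
\end{equation}
and $\cO_p$ is the only maximal orbit of rotation number $p/m$, up to powers of $\rot$.

After rotating the table, we may assume that $h$ is maximal at $0$. We write
$$
h=R(1-V),\qquad V(\psi)=\frac a2\psi^2+\sum_{j\geq3}\frac{v_j}j\psi^j,\qquad a=1-\frac1{R\kappa}\in(0,1).
$$
Then $\Omega\in\cS_m^*$ if and only if $v_3\neq0$. By analyticity, the numbers $R,a,v_3,v_4,\dots$ determine the table.

From now on we use the coordinates of Subsection \ref{ss:support}. We write the angular coordinate of the incoming line as $-\varphi+x$, and that of the outgoing line as $\varphi+y$. The rotation $\rot^{-p}$ turns the latter into $-\varphi+y$. By \eqref{e:BM}, the return map $G=\rot^{-p}F$ has the generating function $2R\sin\varphi\cdot\Lambda(x,y)$, where
\begin{equation}\label{e:Lambda}
\Lambda:=(1-V(\psi))\,w(\delta),\quad w(\delta):=\cos\delta+t\sin\delta,\quad\psi:=\frac{x+y}2,\quad\delta:=\frac{y-x}2,
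\end{equation}
and $t:=\cot\varphi$.

Dividing the area form by a constant $c>0$ replaces $B(E)$ with $B(cE)/c$. We do this with $c=2R\sin\varphi$, and henceforth $B(E)=\sum_{k\geq1}b_kE^k$ denotes the normal form of the map generated by $\Lambda$. It depends on $p$ only through $t$, which we now treat as a free parameter. The quadratic part of $\Lambda$ is $-\frac12(a\psi^2+\delta^2)$, so the linearized orbits satisfy
$$
a(x_{i-1}+2x_i+x_{i+1})=x_{i-1}-2x_i+x_{i+1}.
$$
Hence $\cO_p$ is hyperbolic, and its exponent $\chi=b_1$ is given, for every $p$, by
\begin{equation}\label{e:chi}
\tanh^2(\chi/2)=a.
\end{equation}

We fix $a$, and we give the \emph{weight} $1$ to $t$ and the weight $j-2$ to $v_j$.

\begin{lemma}\label{l:weights}
For $k\geq2$, $b_k$ is a polynomial in $t,v_3,\dots,v_{2k}$ whose monomials have weight at most $2k-2$. It is even in $t$, and it is unchanged when all the $v_j$ with $j$ odd change sign.
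\end{lemma}

\begin{proof}
The linear part of $\Lambda$ only translates the coordinate $r$, and its quadratic part is fixed. In the usual order by order construction, $b_k$ and the coefficients of the normalizing map are polynomials in the Taylor coefficients of $\Lambda$ of degree at least $3$. Replacing $\Lambda$ with $\varepsilon^{-2}\Lambda(\varepsilon x,\varepsilon y)$ multiplies the coefficients of degree $n$ by $\varepsilon^{n-2}$, and $b_k$ by $\varepsilon^{2k-2}$. By \eqref{e:Lambda}, the coefficients of degree $n\geq3$ have weight at most $n-2$. This proves the first assertion.

Changing the sign of $t$ amounts to exchanging $x$ and $y$ in $\Lambda$. This replaces $G$ with $\iota G^{-1}\iota$, where $\iota(x,r):=(x,-r)$. The exchange of $\xi$ and $\eta$ conjugates \eqref{e:nf} to its inverse and, like $\iota$, it reverses the area form. So $B$ is unchanged. Finally, conjugating by $(x,r)\mapsto(-x,-r)$ changes the signs of $t$ and of the odd $v_j$.
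\end{proof}

By Lemma \ref{l:weights}, for each $k\geq2$ there are numbers $\alpha_k,\beta_k,\alpha_k',\beta_k'$, depending only on $a$, such that
\begin{align}
b_k&=\alpha_kv_{2k}+\beta_kv_3v_{2k-1}+f_k,\label{e:first}\\
b_{k+1}-b_{k+1}|_{t=0}&=t^2\big(\alpha_k'v_{2k}+\beta_k'v_3v_{2k-1}\big)+g_k,\label{e:second}
\end{align}
where $f_k$ and $g_k$ are polynomials in $t$ and in the $v_j$ with $3\leq j\leq2k-2$. The part of \eqref{e:first} which involves $v_{2k-1}$ and $v_{2k}$ is the same for all $t$. This is why we need \eqref{e:second}.

\subsection{Variation of the normal form with the boundary}\label{ss:variation}

We view $x$, $y=x\circ G$, $\psi$ and $\delta$ as formal series in the Birkhoff coordinates. The \emph{harmonic} of a monomial $\xi^i\eta^j$ is $i-j$. We denote by $\langle f\rangle$ the part of harmonic $0$ of a series $f$. It is a series in $E$, and $\langle f\circ G\rangle=\langle f\rangle$.

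\begin{lemma}\label{l:variation}
For $j\geq3$, we have $j\,\partial B/\partial v_j=M_j$, where $M_j:=\langle\psi^jw(\delta)\rangle$.
\end{lemma}

\begin{proof}
Let a dot stand for $\partial/\partial v_j$, and say that a vector field $Y$ has Hamiltonian $f$ if $\imath_Y(dr\wedge dx)=df$ and $f$ vanishes at the fixed point. Let $Y:=\dot G\circ G^{-1}$. Differentiating the identity $G^*(r\,dx)-r\,dx=d(\Lambda(x,y))$ gives
$$
G^*\big(\imath_Y(dr\wedge dx)\big)+d(r'\dot y)=d(\dot\Lambda+r'\dot y).
$$
So $Y$ has Hamiltonian $\dot\Lambda\circ G^{-1}$, where $\dot\Lambda=-\psi^jw(\delta)/j$.

On the other hand, write $G=CNC^{-1}$, where $N$ is the normal form \eqref{e:nf} and $C$ preserves area. The field $\dot N\circ N^{-1}=\dot B'(E)(\xi\partial_\xi-\eta\partial_\eta)$ has Hamiltonian $-\dot B(E)$. If $f$ is the Hamiltonian of $\dot C\circ C^{-1}$, then $Y$ has Hamiltonian $-\dot B(E)+f-f\circ G^{-1}$. We conclude by applying $\langle\cdot\rangle$ to both expressions.
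\end{proof}

Since $\partial_x\partial_y\Lambda(0,0)=(1-a)/4\neq0$, no eigenvector of $DG_O$ is vertical. Hence the parts of harmonic $1$ and $-1$ of $\psi$ are $\xi f_+(E)$ and $\eta f_-(E)$, with $f_\pm(0)\neq0$. We take these two series as new variables, which we still call $\xi$ and $\eta$, and we denote their product by $I$. This affects neither the harmonics nor the fact that $G$ multiplies $\xi$ and $\eta$ by $e^{\pm B'(E)}$. We have $I=cE+O(E^2)$, where $c\neq0$ depends only on $a$.

Now $\psi=\xi+\eta+\cdots$, so that $M_{2k}=\binom{2k}kI^k+O(I^{k+1})$. By Lemma \ref{l:variation},
\begin{equation}\label{e:alpha}
\alpha_k\neq0,\qquad\forall\,k\geq2.
\end{equation}
Also $M_{2k-1}=O(I^k)$, so $M_{2k-1}/M_{2k}$ is a power series in $I$. The next formula is proved in Appendix \ref{app}.

\begin{prop}\label{p:det}
For $k\geq2$, the coefficient of $t^2v_3I$ in $M_{2k-1}/M_{2k}$ is
$$
D_k=-\frac{8(k-1)a^2}{9(1-a^2)(3+a)^2}\left(15-6a-5a^2+\frac{k-2}{k+1}\cdot\frac{171+51a+54a^2+46a^3-a^4-a^5}{(3+a)(5+10a+a^2)}\right).
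$$
In particular, $D_k<0$ for all $a\in(0,1)$.
\end{prop}

\begin{corollary}\label{c:det}
For all $k\geq2$ and $a\in(0,1)$, we have $\alpha_k\beta_k'-\alpha_k'\beta_k\neq0$.
\end{corollary}

\begin{proof}
Let $n_2:=2$, and $n_k:=1$ for $k\geq3$. By \eqref{e:first} and \eqref{e:second},
\begin{align*}
\partial B/\partial v_{2k}&=\alpha_kE^k+(\alpha_k't^2+*)E^{k+1}+O(E^{k+2}),\\
\partial B/\partial v_{2k-1}&=n_k\beta_kv_3E^k+(n_k\beta_k'v_3t^2+*)E^{k+1}+O(E^{k+2}),
\end{align*}
where the stars do not depend on $t$. The coefficient of $t^2v_3E$ in the quotient of the second series by the first one is thus $n_k(\alpha_k\beta_k'-\alpha_k'\beta_k)/\alpha_k^2$. By Lemma \ref{l:variation}, it is also equal to $\frac{2k}{2k-1}\,cD_k\neq0$.
\end{proof}

\subsection{Reconstruction of the boundary}

\begin{proof}[Proof of Theorem \ref{t:two}]
By \eqref{e:chi}, the two tables have the same $a$. They also have the same $R$, so their coefficients $b_k$ agree for $t=t_1:=\cot(\pi/m)$ and for $t=t_2:=\cot(2\pi/m)$. As $m\geq4$, we have $t_1>t_2\geq0$.

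Let $k\geq2$, and assume that $v_j=\widetilde v_j$ for $3\leq j\leq2k-2$. This assumption is empty when $k=2$. We use \eqref{e:first} at $t_1$. We also subtract \eqref{e:second} at $t_2$ from \eqref{e:second} at $t_1$, and divide by $t_1^2-t_2^2$. Comparing the two tables, we get
$$
\begin{pmatrix}\alpha_k&\beta_k\\ \alpha_k'&\beta_k'\end{pmatrix}
\begin{pmatrix}v_{2k}-\widetilde v_{2k}\\ v_3v_{2k-1}-\widetilde v_3\widetilde v_{2k-1}\end{pmatrix}=0.
$$
By Corollary \ref{c:det}, $v_{2k}=\widetilde v_{2k}$ and $v_3v_{2k-1}=\widetilde v_3\widetilde v_{2k-1}$.

For $k=2$, this gives $v_4=\widetilde v_4$ and $v_3=\pm\widetilde v_3$. By Lemma \ref{l:weights}, we may replace $\tO$ with its mirror image, and so assume that $v_3=\widetilde v_3$. Since $v_3\neq0$, the induction then continues for all $k\geq3$. The two support functions have the same Taylor series at $0$, hence they are equal.
\end{proof}

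\begin{proof}[Proof of Theorem \ref{t:main}]
By Subsection \ref{ss:polygons}, Theorem \ref{t:bnf} applies for $p=1$ and $p=2$, with $q=1$, $p'=1$ and $q'=0$. So $\cO_1$ and $\cO_2$ have the same normal forms in both tables. By \eqref{e:sameL} and \eqref{e:R}, the tables have the same $R$. We conclude by Theorem \ref{t:two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:def}]
The first step is standard (see \cite[Proposition 3.2.2]{Si}). For each rational $\omega$, the function $\tau\mapsto\ML_{\Omega_\tau}(\omega)$ is continuous. Its values lie in the length spectrum of $\Omega_0$, which has measure zero by Sard's theorem, so it is constant. The set of $\tau$ for which $\Omega_\tau$ is isometric to $\Omega_0$ is closed. It is also open, by Lemma \ref{l:dense} and Theorem \ref{t:main}. Hence it is all of $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:axis}]
A reflection of the table fixes the origin, which is its centroid, and permutes the farthest points. Composing it with a power of $\rot$, we obtain a reflection which fixes a given farthest point. So $V$ and $\widetilde V$ are even. By Theorem \ref{t:bnf} with $p=q=1$, and by \eqref{e:sameL}, \eqref{e:R} and \eqref{e:chi}, the tables have the same $R$, the same $a$, and the same $b_k$ at $t=\cot(\pi/m)$. By \eqref{e:first} and \eqref{e:alpha}, we get $v_{2k}=\widetilde v_{2k}$ by induction on $k$.
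\end{proof}

If $v_3=0$ and the table has no axis, the first non-zero odd coefficient should take over the role of $v_3$. We have not determined the sign of the corresponding determinants.

\begin{question}
Does Theorem \ref{t:main} hold for all $\Omega\in\cS_m$? Does it hold for $m=2$ and $m=3$, where only one of the orbits $\cO_p$ is available?
\end{question}

\appendix
\section{Computation of the determinant}\label{app}

We prove Proposition \ref{p:det}, using the variables $\xi,\eta$ and $I=\xi\eta$ of Subsection \ref{ss:variation}. The coefficient we look for does not involve the $v_j$ with $j\geq4$, so we set them equal to zero. The notation introduced below is local to this appendix.

\subsection{The equation for $\psi$}

Let $T$ be the operator which multiplies the harmonic $l$ by $\tanh(lB'(E)/2)$. It maps $f\circ G+f$ to $f\circ G-f$, and so $\delta=T\psi$. The orbit equation $\partial_y\Lambda+(\partial_x\Lambda)\circ G=0$ is likewise equivalent to $\partial_\psi\Lambda=T\partial_\delta\Lambda$, that is,
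\begin{equation}\label{e:EL}
V'(\psi)\,w(\delta)=-T\big[(1-V(\psi))\,w'(\delta)\big].
\end{equation}
Set $u:=\tanh^2(B'(E)/2)=a+O(I)$, and
$$
\Theta:=T/\sqrt u,\qquad d:=\Theta\psi,\qquad s:=t\sqrt u,\qquad b:=v_3/u,\qquad\hat a:=a/u.
$$
Let $C_l:=\xi^l+\eta^l$ and $S_l:=\xi^l-\eta^l$. Then $\Theta1=0$, $\Theta C_l=\sigma_lS_l$ and $\Theta S_l=\sigma_lC_l$, where
$$
\sigma_1=1,\qquad\sigma_2=\frac2{1+u},\qquad\sigma_3=\frac{3+u}{1+3u},\qquad\sigma_4=\frac{4(1+u)}{1+6u+u^2}.
$$
After division by $u$, equation \eqref{e:EL} becomes
\begin{equation}\label{e:model}
(\Theta^2-1)\psi=(\hat a-1)\psi+b\psi^2+s(\hat a\psi+b\psi^2)d-s\,\Theta\Big[\frac{d^2}2+\frac{\hat a\psi^2}2+\frac{b\psi^3}3\Big]+\cdots.
\end{equation}
Each omitted term has some degree $n\geq3$ in $(\psi,d)$, and degree at most $n-3$ in $(s,b)$.

We regard $u,s,b$ as independent parameters, and solve \eqref{e:model} degree by degree in $(\xi,\eta)$ for
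$$
\psi=\psi_1+\psi_2+\cdots,\qquad\hat a=1+\hat a_1I+\cdots.
$$
Here $\psi_1=C_1$, and $\psi_n$ has no harmonic $\pm1$ for $n\geq2$. Since $\sigma_l^2\neq1$ for $l\neq\pm1$, these harmonics of the equation determine $\psi$, while the harmonic $1$ determines $\hat a$. Multiplication by a series in $I$ commutes with $\Theta$. By uniqueness, the actual series $\psi$ is therefore obtained by substituting for $u,s,b$ their values as series in $I$.

By induction, $\psi_n$ has degree at most $n-1$ in $(s,b)$, and $\hat a_1$ has degree at most $2$. Their terms of top degree are not affected by the terms omitted in \eqref{e:model}. Only these top degree terms are used below, and for the same reason we may replace $w(\delta)$ with $1+sd$.

\subsection{The solution up to degree four}

Write $d_n:=\Theta\psi_n$. In degree $2$, we have $(\Theta^2-1)\psi_2=b(C_2+2I)+s(1-\sigma_2)S_2$. Hence
$$
\psi_2=b(PC_2-2I)+sQS_2,\qquad P=\frac{(1+u)^2}{(1-u)(3+u)},\qquad Q=-\frac{1+u}{3+u}.
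$$
We also set $N:=Q(\sigma_2-2)=\frac{2u}{3+u}$. In degree $3$,
$$
(\Theta^2-1)\psi_3=\hat a_1I\psi_1+2b\psi_1\psi_2+s(\psi_1d_2+\psi_2d_1+b\psi_1^2d_1)-s\,\Theta\big[d_1d_2+\psi_1\psi_2+\tfrac b3\psi_1^3\big].
$$
Apart from the term $\hat a_1I\psi_1$, the coefficients of $s^2$ and of $sb$ on the right are respectively
$$
(\sigma_3-1)C_3+2Q(\sigma_2-1)IC_1\quad\text{and}\quad\big(2Q+P(1+\sigma_2)(1-\sigma_3)+1-\tfrac13\sigma_3\big)S_3.
$$
Thus, up to terms which do not contain $s$, we have $\hat a_1=Ws^2$ and $\psi_3=s^2YC_3+sbZS_3$, with
$$
W=\frac{2(1-u)}{3+u},\qquad Y=\frac{1+3u}{4(1+u)},\qquad Z=-\frac{(1+3u)(3+3u+2u^2)}{3(1-u^2)(3+u)}.
$$
In degree $4$,
\begin{align*}
(\Theta^2-1)\psi_4={}&\hat a_1I\big(\psi_2+s\psi_1d_1-\tfrac s2\Theta[\psi_1^2]\big)+b(2\psi_1\psi_3+\psi_2^2)\\
&+s(\psi_1d_3+\psi_2d_2+\psi_3d_1)+sb(\psi_1^2d_2+2\psi_1\psi_2d_1)\\
&-s\,\Theta\big[d_1d_3+\tfrac12d_2^2+\psi_1\psi_3+\tfrac12\psi_2^2+b\psi_1^2\psi_2\big].
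\end{align*}
The coefficient of $s^2b$ in $\psi_4$ is therefore $X_0I^2+X_2IC_2+X_4C_4$, where
\begin{align*}
X_0&=2(W+Q^2-N),\\
(\sigma_2^2-1)X_2&=WP+2Y+Z(\sigma_3-1)(1+\sigma_2),\\
(\sigma_4^2-1)X_4&=2Y+Q^2+Z(1+\sigma_3)(1-\sigma_4)\\
&\qquad+PQ(2\sigma_2-\sigma_4-\sigma_2^2\sigma_4)+Q(2+\sigma_2-\sigma_4).
\end{align*}
Explicitly,
\begin{gather*}
X_0=\frac{14-16u-6u^2}{(3+u)^2},\qquad X_2=\frac{-69-6u+72u^2+54u^3+13u^4}{6(1-u)(3+u)^3},\\
X_4=\frac{(1+6u+u^2)(345+855u+1122u^2+678u^3+181u^4+19u^5)}{6(1-u^2)(3+u)^3(5+10u+u^2)}.
\end{gather*}

\subsection{The averages}

Let $j:=2k-1$ and $\varepsilon:=\frac1{k+1}$. All the expressions below are homogeneous, so we set $I=1$, and we write $[f]:=\langle f\rangle/\binom{2k}k$. Every average that we need follows from
$$
[\psi_1^{2k-2}]=\frac k{2j},\qquad[\psi_1^{2k}]=1,\qquad[\psi_1^{2k+2}]=4-2\varepsilon,
$$
and from the identities
\begin{gather*}
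C_2=\psi_1^2-2,\qquad C_3=\psi_1^3-3\psi_1,\qquad C_4=\psi_1^4-4\psi_1^2+2,\\
S_1^2=\psi_1^2-4,\qquad S_2=\psi_1S_1,\qquad S_3=(\psi_1^2-1)S_1.
\end{gather*}

Let $A:=PC_2-2$. The term of order $I^k$ in $M_j/\binom{2k}k$ is $b\rho$, where
$$
\rho:=j[\psi_1^{j-1}A]=(k-1)P-k.
$$
The coefficient of $s^2I^{k+1}$ in $M_{2k}/\binom{2k}k$ is
\begin{align*}
\mu&:=\big[2kY\psi_1^jC_3+kjQ^2\psi_1^{j-1}S_2^2+2kQ\psi_1^jS_2S_1+Q\sigma_2\psi_1^{2k}C_2\big]\\
&\phantom{:}=2k\varepsilon\big((k-1)Y-jQ^2+N\big).
\end{align*}
The coefficient of $s^2bI^{k+1}$ in $M_j/\binom{2k}k$ is $\nu:=\nu_1+\nu_2+\nu_3+\nu_4$, where
\begin{align*}
\nu_1&:=j\big[\psi_1^{j-1}(X_0+X_2C_2+X_4C_4)\big]=\tfrac k2X_0+(k-1)X_2+(k-1)(k-2)\varepsilon X_4,\\
\nu_2&:=j(j-1)\big[\psi_1^{j-2}(YAC_3+QZS_2S_3)\big]\\
&\phantom{:}=2(k-1)\Big(Y\big((k^2-2k+3)\varepsilon P-k+2\big)-3(k-1)\varepsilon QZ\Big),\\
\nu_3&:=\big[3\tbinom j3Q^2\psi_1^{j-3}AS_2^2+j(j-1)Q\psi_1^{j-2}AS_2S_1+jQ\sigma_2\psi_1^{j-1}(AC_2+PS_2^2)\big]\\
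&\phantom{:}=2(k-1)\big(1-(k-2)\varepsilon P\big)\big((2k-3)Q^2-N\big),\\
\nu_4&:=Z\big[\sigma_3\psi_1^jC_3+j\psi_1^{j-1}S_3S_1\big]=(k-1)\varepsilon(\sigma_3-3)Z.
\end{align*}

We now return to the parameters $a,t,v_3$. We have $s^2b=t^2v_3$, so the term of order $I$ in $M_j/M_{2k}$ contributes $\nu-\rho\mu$ to $D_k$. The leading term $b\rho=v_3\rho/u$ also contributes, because the coefficient of $t^2I$ in $u=a/\hat a$ is $-a^2W$. Denoting $d/du$ by a prime, we obtain
\begin{equation}\label{e:Dk}
D_k=\nu-\rho\mu-W(u\rho'-\rho),\qquad\text{evaluated at }u=a.
\end{equation}

The right side of \eqref{e:Dk}, multiplied by $k+1$, is a polynomial in $k$ of degree at most $3$. Its coefficient of $k^3$ is
$$
2Y(P-1)+4(1-P)Q^2-2(P-1)(Y-2Q^2)=0.
$$
It vanishes at $k=1$, since $\frac12X_0+N-Q^2-W=0$. Consequently,
$$
D_k=(k-1)\Big(D_2+\frac{k-2}{k+1}D_*\Big),
$$
where $6D_*$ is the value of this polynomial at $k=-1$. Evaluating at $k=2$ and at $k=-1$, we find
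\begin{align*}
D_2={}&X_0+X_2+2(YP-QZ)+2(Q^2-N)+\tfrac13(\sigma_3-3)Z\\
&-\tfrac43(P-2)(Y-3Q^2+N)-W(uP'-P+2),\\
6D_*={}&6X_4-24(YP+QZ)+12P(5Q^2+N)\\
&-2(\sigma_3-3)Z+2(1-2P)(3Q^2-2Y+N).
\end{align*}
We insert the values found above, together with $P'=\frac{8(1+u)}{(1-u)^2(3+u)^2}$. This gives
$$
D_2=-\frac{8u^2(15-6u-5u^2)}{9(1-u^2)(3+u)^2},\qquad D_*=-\frac{8u^2(171+51u+54u^2+46u^3-u^4-u^5)}{9(1-u^2)(3+u)^3(5+10u+u^2)}.
$$
Setting $u=a$ proves Proposition \ref{p:det}. \qed

\end{document}
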